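\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\sd}{\mathsf d}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}

\title{Edge universality of covariance matrices of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
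Let $X$ be an $M\times N$ matrix with independent real entries of mean zero and variance one. We show that the extreme eigenvalues of $X^TX$ are universal at both edges along \emph{every} sequence $M=M(N)\ge N$, provided that the fourth powers of the entries are uniformly integrable. For i.i.d.\ entries a finite fourth moment is also necessary. In particular we obtain the Tracy--Widom law for the smallest eigenvalue when $M/N\to1$ and $M-N\to\infty$, a case left open by Pillai and Yin. For i.i.d.\ entries with $2+\varepsilon$ moments and $M=O(N)$ we determine the joint law of the smallest eigenvalues, and give a necessary and sufficient condition for universality in terms of $M-N$ and the tail of the entries. When $M-N$ is bounded, finite variance suffices. The main tool is a closed system of equations, derived from rotation invariance, which shows that a single matrix entry acts on the edge of the spectrum as a dilation.
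\end{abstract}

\section{Introduction}

We study the extreme eigenvalues of a covariance matrix without any restriction on the shape of the data matrix. Let $X=(\xi_{ij})$ be an $M\times N$ matrix with independent real entries such that
\begin{equation}\label{moments}
\E\xi_{ij}=0,\qquad \E\xi_{ij}^2=1 .
\end{equation}
Throughout, $N\to\infty$ and $M=M(N)\ge N$ is arbitrary; the case $M<N$ follows by transposition. We write $\lambda_1(X)\le\dots\le\lambda_N(X)$ for the eigenvalues of $X^TX$, and $W$ for an $M\times N$ matrix with independent standard Gaussian entries.

The positions of the two edges, and the relative sizes of the fluctuations there, are
\[
E_+=(\sqrt M+\sqrt N)^2,\qquad E_-=(\sqrt M-\sqrt{N-1})^2,\qquad w_\pm=E_\pm^{-1/3}(MN)^{-1/6}.
\]
We therefore consider the rescaled eigenvalues
\begin{equation}\label{chi}
\chi^+_j(X)=\frac1{w_+}\log\frac{\lambda_{N+1-j}(X)}{E_+},\qquad
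\chi^-_j(X)=\frac1{w_-}\log\frac{\lambda_j(X)}{E_-}.
\end{equation}
This normalization covers both the hard edge, where $M-N$ is bounded, and the soft edges. For two sequences of random vectors, $U_N\simeq U_N'$ means that $\E f(U_N)-\E f(U'_N)\to0$ for all bounded continuous $f$. We put $f=0$ if a coordinate is not finite.

\subsection{Review of previous work}

Suppose first that $N/M\to d\in(0,1]$. Pillai and Yin \cite{PY} proved edge universality for entries with sub-exponential tails: for the largest eigenvalue in all cases, and for the smallest if $d\ne1$. This followed results of Soshnikov \cite{So}, P\'ech\'e \cite{Pe}, and Feldheim and Sodin \cite{FS} for symmetric laws. For i.i.d.\ entries distributed as $\xi$, Ding and Yang \cite{DY} showed that the largest eigenvalue has the Tracy--Widom limit exactly when $t^4\PP(|\xi|>t)\to0$. Rates of convergence are in \cite{SX}. Recent results on dependent entries and on correlation matrices are in \cite{CL,LPZZ}.

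The smallest eigenvalue is less sensitive to the tails. Its first order limit needs only \eqref{moments}, by a theorem of Tikhomirov \cite{Ti}. The work closest to ours is that of Bao, Lee and Xu \cite{BLX}. They take $d<1$ and a symmetric law with a density and with $\PP(\xi>t)=ct^{-\alpha}+O(t^{-\alpha-\varepsilon})$, where $2<\alpha<4$. They find a transition from Tracy--Widom to Gaussian fluctuations at $\alpha=8/3$, and a shift of the edge that is visible when $\alpha\le10/3$. A similar transition occurs for sparse matrices \cite{HLY,HK,HY}; see \cite{HLS} for sparse covariance matrices in the Tracy--Widom phase.

For bounded $M-N$, Tao and Vu \cite{TV} proved universality of the smallest eigenvalues under a moment assumption of high order; see also \cite{ChL,Wa}. For $M/N\to\infty$, edge universality is known for symmetric sub-Gaussian entries \cite{Pe,FS}, and for entries with all moments when $M\le N^C$ \cite{BKYY}.

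Section 1.4 of \cite{PY} raises the regimes $M/N\to\infty$ and $M/N\to1$, and singles out the smallest eigenvalue in the latter as the harder problem. When $1\ll M-N\ll N$, the Gaussian limit was established recently by Li, Valk\'o and Xu \cite{LVX}. We know of no earlier universality result covering this range.

\subsection{Key results}

From now on $K$ is a fixed positive integer, and $\chi^\pm=(\chi_1^\pm,\dots,\chi_K^\pm)$.

\begin{theorem}[Universality for every shape]\label{thm1}
Assume \eqref{moments}, and that the variables $\xi_{ij}^4$ are uniformly integrable over $i,j,N$. Then for every sequence $M(N)\ge N$,
\[
\chi^+(X)\simeq\chi^+(W)\qquad\text{and}\qquad\chi^-(X)\simeq\chi^-(W).
\]
In particular $\chi_1^+(X)$ converges to the Tracy--Widom law $\mathrm{TW}_1$, and so does $-\chi_1^-(X)$ whenever $M-N\to\infty$.

Conversely, if the entries are copies of a fixed $\xi$ with \eqref{moments} and $\E\xi^4=\infty$, there is a sequence $M(N)$ along which $|\chi_1^+(X)|$ and $|\chi_1^-(X)|$ both tend to infinity in probability.
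\end{theorem}

For a given sequence $M(N)$ much heavier tails can be treated. Let the entries be copies of a variable $\xi$ satisfying \eqref{moments}, whose law may depend on $N$. Set
\begin{equation}\label{rv}
s=(MN)^{-1/2},\qquad y=\sqrt s\,\xi,\qquad r=\E\frac{\xi^2y^2}{1+y^2},\qquad v=\E\frac{y^4}{(1+y^2)^2}.
\end{equation}
We assume that, for some fixed $\varepsilon>0$ and all large $N$,
\begin{equation}\label{tail}
r\sqrt{M/N}\le N^{-\varepsilon}.
\end{equation}
This holds if $\E\xi^4$ is bounded. It also holds if $M=O(N)$ and $\E|\xi|^{2+\varepsilon'}$ is bounded for some $\varepsilon'>0$. At the upper edge, and only there, we exclude outliers by also assuming
\begin{equation}\label{noout}
MN\,\PP(|y|>\delta)\to0\qquad\text{for every }\delta>0 .
\end{equation}

\begin{theorem}[Joint law for heavy tails]\label{thm2}
Fix an edge and drop the sign $\pm$. Assume \eqref{tail}, and at the upper edge also \eqref{noout}. Let $\ell=w+\sqrt v$, and let $\mathfrak g$ be a standard Gaussian variable independent of $W$. There are deterministic numbers $b=O(r)$ such that
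\begin{equation}\label{joint}
\Bigl(\frac{w\chi_1(X)-b}{\ell},\ \bigl(\chi_j(X)-\chi_1(X)\bigr)_{j=2}^K\Bigr)\simeq
\Bigl(\frac{w\chi_1(W)+\sqrt v\,\mathfrak g}{\ell},\ \bigl(\chi_j(W)-\chi_1(W)\bigr)_{j=2}^K\Bigr).
\end{equation}
At the lower edge, $b=-(1+o(1))r+O(s)$.
\end{theorem}

Thus the gaps are always universal. The law of the entries is seen only through a common factor, which is asymptotically $\exp(b+\sqrt v\,\mathfrak g)$.

\begin{corollary}[Sharp conditions at the lower edge]\label{cor}
Let $\xi$ have a fixed law with \eqref{moments} and $\E|\xi|^{2+\varepsilon}<\infty$ for some $\varepsilon>0$. Let $a=M-N=O(N)$.
\begin{itemize}
\item[(i)] $\chi^-(X)\simeq\chi^-(W)$ if and only if $(1+a)^{2/3}\,\E[\xi^2\min(\xi^2/N,1)]\to0$.
\item[(ii)] There are numbers $b_N$ with $\chi^-(X)-(b_N,\dots,b_N)\simeq\chi^-(W)$ if and only if
\[
(1+a)^{4/3}\,\E\min(\xi^4/N^2,1)\to0 .
\]
\end{itemize}
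If $a\asymp N^\vartheta$ with $0<\vartheta\le1$, the two conditions are respectively
\[
\lim_{t\to\infty}t^{2+4\vartheta/3}\,\PP(|\xi|>t)=0\qquad\text{and}\qquad \lim_{t\to\infty}t^{8\vartheta/3}\,\PP(|\xi|>t)=0 .
\]
\end{corollary}

\begin{remark}
For $\vartheta=1$ the exponents are the thresholds $10/3$ and $8/3$ discovered in \cite{BLX}. Here they are obtained without symmetry, a density, or any regularity of the tail. For $a=O(N^{3/4})$ the condition in (ii) always holds.
\end{remark}

At the hard edge the extra $\varepsilon$ can be removed.

\begin{theorem}[Hard edge under finite variance]\label{thm3}
Let the entries be copies of a fixed $\xi$ satisfying only \eqref{moments}. If $M-N$ is bounded, then $\chi^-(X)\simeq\chi^-(W)$.
\end{theorem}

In particular, Edelman's limit law \cite{Ed} for the least singular value of a square matrix holds for every entry law with mean zero and variance one.

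\subsection{Main ideas}

Let $F$ be a smoothed function of the edge eigenvalues. In the Green function comparison of \cite{EYY,PY}, two matching moments are enough because the derivatives of $F$ in the entries are small at a soft edge. This gain is a negative power of $M-N$, and it disappears as the hard edge is approached.

We use only that the derivatives are bounded, up to factors $N^\varepsilon$, and we find the gain in their expectations. Put $Y=\sqrt sX$ and $\Gamma(S)=\E F(Y+S)$, where $S$ is a deterministic matrix supported in a bounded corner. The invariance of $F$ under rotations of rows and of columns, together with integration by parts, gives four linear matrix equations involving $\nabla\Gamma$. Their error terms involve the same unknowns on a larger corner, with a small coefficient. Solving them shows that an entry $u$ of $Y$ multiplies the edge eigenvalues by about
\[
1+\frac{su^2}{1+u^2}\quad\text{(lower edge)},\qquad 1+\frac{su^2}{1-u^2}\quad\text{(upper edge)}.
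\]
The first expression is bounded in $u$, which is why the lower edge tolerates heavy tails. We need neither eigenvalue rigidity nor Dyson Brownian motion.

Several ingredients come from earlier work. Smoothed counting functions are used as in \cite{EYY,PY,LLM}. Interpolation with a moving edge appears in \cite{LS}. Conditioning on the clusters of large entries follows Aggarwal \cite{Ag}, and the induction on the spectral scale follows \cite{BK}. Our removal of odd moments plays the role of the expansion in unmatched indices in \cite{SX}. Identities derived from invariance are classical under the name of loop equations; see \cite{BH} for a different way to deduce universality from them. Theorem~\ref{thm3} is proved separately, by the sampling method of \cite{TV} combined with a uniform integrability argument.

\subsection{Comments on the remaining cases}

Theorem~\ref{thm2} applies at both edges to sparse matrices with $M\asymp N$ and $N^\varepsilon$ nonzero entries $\pm1$ per column on average, after normalization. With $\sqrt{\log N}$ such entries per column there are zero columns, so that $\lambda_1=0$. Hence the right side of \eqref{tail} cannot be replaced by $o(1)$ for laws that depend on $N$. For a fixed law and $M=O(N)$, we expect Theorem~\ref{thm2} at the lower edge to hold under \eqref{moments} alone. We prove this only for bounded $M-N$. We treat real entries only, and we do not track rates of convergence.

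\subsection{Organization of the paper}

Section~\ref{s2} fixes the notation. Section~\ref{s3} states the technical results, from which Section~\ref{s4} derives Theorems~\ref{thm1} and~\ref{thm2} and Corollary~\ref{cor}. Section~\ref{s5} proves Theorem~\ref{thm3}. The technical results are proved in Sections~\ref{s6} and~\ref{s7}.

\section{Preliminaries}\label{s2}

We write $\zeta\prec\Lambda$, or $\zeta=O_\prec(\Lambda)$, if $\|\zeta\|_{L^p}\le C_{p,\varepsilon}N^\varepsilon\Lambda$ for all $p<\infty$ and $\varepsilon>0$, uniformly in all indices and parameters that have not been declared fixed. An event has \emph{high probability} if its complement has probability $O(N^{-D})$ for every $D$. Since $M$ may grow arbitrarily fast, Sections~\ref{s6} and~\ref{s7} never take a union of such events over the rows.

We use the following facts about the Gaussian case. The vector $\chi^+(W)$ converges to the top $K$ points of the $\mathrm{Airy}_1$ point process, the first of which has law $\mathrm{TW}_1$ \cite{RRV}. If $M-N\to\infty$, then $-\chi^-(W)$ has the same limit: see \cite{FS,RRV} for $\liminf M/N>1$ and \cite{LVX} for $M/N\to1$. In that case, writing $N$ for $N-1$ changes $\log E_-$ by $o(w_-)$. If $M-N$ is fixed, $(N\lambda_j(W))_{j\le K}$ converges in law to a vector in $(0,\infty)^K$ \cite{RR}. In particular $\chi^\pm(W)$ is always tight, so that it suffices to prove our statements for $f\in C_c^\infty$.

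\subsection{Scales}

Fix an edge and drop the sign from $w_\pm$. Put $\phi=\sqrt{M/N}$ and $\omega_*=\sqrt{E_\pm/M}$. Then $Ms=\phi$, $Ns=1/\phi$, $\phi s=1/N$ and $sE_\pm=\phi\omega_*^2$. Moreover
\begin{equation}\label{scales}
\max\Bigl(\frac1{2N},1-\frac1\phi\Bigr)\le\omega_*\le2,\qquad \phi w=(N\omega_*)^{-2/3},\qquad \frac sw=\omega_*^{2/3}N^{-1/3}.
\end{equation}
Let $\ell$ be any number in $[w,w+M^{-1/2}]$. By \eqref{scales},
\begin{equation}\label{scales2}
\ell\le C,\qquad\phi\omega_*^2\ell\le CN^{-1/2},\qquad\phi\ell^2\le Cw,\qquad\Delta:=s/\ell\le CN^{-1/3}.
\end{equation}
For an arbitrary fixed constant $C_1$, define
\[
\mathbf I=\Bigl\{\omega>0:\ \Bigl|\log\frac\omega{\omega_*}\Bigr|\le C_1\ell+\frac1{\phi\log N}\Bigr\},\qquad x(\omega)=\phi\omega^2-\phi-\phi^{-1}.
\]
Uniformly on $\mathbf I$ we have $\omega\asymp\omega_*$ and $x(\omega)\to\pm2$, with the sign of the edge.

\subsection{Admissible laws}

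At the lower edge let $R=N$. At the upper edge let $R=R_N$ satisfy $1/\log N\le R\to0$. Fix $\varepsilon_0\in(0,1)$ and let $\varrho\in[N^{-1},N^{-\varepsilon_0}]$.

\begin{definition}
The law of a variable $y\in[-R,R]$ is \emph{admissible} if
\[
\E\min(y^4,|y|)+\bigl|\E[y;|y|\le1]\bigr|+\bigl|\E[y^2;|y|\le1]-s\bigr|\le\varrho/M .
\]
The class $\mathcal M_k$ consists of the $M\times N$ matrices with independent entries, of which at most $k$ are constants in $[-kR,kR]$ and the others have admissible laws.
\end{definition}

Mixtures and reflections of admissible laws are admissible. Note that $\varrho/M\le s$. If $\mu$ is admissible and symmetric, Taylor's formula on $\{|u|\le1\}$ gives
\begin{align}
\Bigl|\int g\dd\mu-g(0)-\frac s2g''(0)\Bigr|&\le\frac{C\varrho}M\|g\|_{C^4[-R,R]},\label{T1}\\
\Bigl|\int ug(u)\,\mu(\mathrm du)-sg'(0)\Bigr|&\le\frac{C\varrho}M\|g\|_{C^3[-R,R]}.\label{T2}
\end{align}

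\subsection{A smoothed observable}

Let $j_\nu=\nu$ at the lower edge and $j_\nu=N+1-\nu$ at the upper edge, for $1\le\nu\le K$. Let $\Theta$ be smooth and nondecreasing, with $\Theta=0$ on $(-\infty,-1]$ and $\Theta=1$ on $[1,\infty)$. Put $\theta=s/(\omega_*\log N)$. Then $\theta=o(w)$ and $\ell/\theta\le N$ for large $N$. For a real $M\times N$ matrix $Z$, with $H=Z^TZ$, set
\[
h_t(z)=\Theta\Bigl(\frac{t-\log z}\theta\Bigr),\qquad I_\nu(t)=\Theta\bigl(2\Tr h_t(H)-2j_\nu+1\bigr),
\]
where $h_t(0)=1$. If $t>\log\lambda_{j_\nu}(Z)+\theta$, then $\Tr h_t(H)\ge j_\nu$ and $I_\nu(t)=1$. If $t<\log\lambda_{j_\nu}(Z)-\theta$, then $\Tr h_t(H)\le j_\nu-1$ and $I_\nu(t)=0$.

A \emph{test function} is an $f\in C_c^\infty(\R^K)$. It may depend on $N$ and on other parameters, provided that its support and each of its derivatives stay bounded. We write $f'=\partial f/\partial u_1$. A \emph{center} is a number $c$ with $|c-\log(\phi\omega_*^2)|\le1/(\phi\log N)$, and we put $\lambda=e^c$. Note that $\lambda/\phi\le C$. Define
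\begin{gather*}
f_c(t)=f\Bigl(\frac{t_1-c}\ell,\frac{t_2-t_1}w,\dots,\frac{t_K-t_1}w\Bigr),\qquad \Phi_f=(-1)^K\partial_1\cdots\partial_Kf_c,\\
F_f(Z)=\int_{\R^K}\Phi_f(t)\prod_{\nu=1}^KI_\nu(t_\nu)\dd t .
\end{gather*}
We have $|\Phi_f|\le Cw^{-K}$. The part of the support of $f_c$ where $|t_\nu-\log\lambda_{j_\nu}|\le\theta$ has volume $O(\theta w^{K-1})$. Therefore
\begin{equation}\label{approx}
F_f(Z)=f_c\bigl(\log\lambda_{j_1}(Z),\dots,\log\lambda_{j_K}(Z)\bigr)+o(1)\qquad\text{uniformly in }Z .
\end{equation}
The gradient of $F_f$ with respect to $H$ is the symmetric matrix
\begin{equation}\label{defA}
A_f=\sum_\nu\int\Phi_f(t)J_\nu(t)\,h'_{t_\nu}(H)\dd t,\qquad
J_\nu(t)=2\Theta'\bigl(2\Tr h_{t_\nu}(H)-2j_\nu+1\bigr)\prod_{\nu'\ne\nu}I_{\nu'}(t_{\nu'}).
\end{equation}
We also set
\[
B_f=ZA_f=\tfrac12\nabla_ZF_f,\qquad Q_f=(\lambda/\phi)A_f .
\]
A dilation of $H$ translates every $I_\nu$ by the same amount. This gives the exact identities
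\begin{equation}\label{dil}
\Tr HA_f=\ell^{-1}F_{f'}=-\partial_cF_f .
\end{equation}

\section{The response to a single entry}\label{s3}

For $\omega\in\mathbb C\setminus\R$ define
\[
\mathcal Z=\begin{pmatrix}0&Z\\Z^T&0\end{pmatrix},\qquad
G(\omega)=\begin{pmatrix}-\omega&Z\\Z^T&-\phi\omega\end{pmatrix}^{-1}.
\]
These matrices are indexed by the \emph{vertices} $\sa,\sbb,\dots$, that is, by the rows and the columns of $Z$.

\begin{theorem}[A priori bound]\label{thmG}
Fix $k$. Uniformly over $Z\in\mathcal M_k$, $\Re\omega\in\mathbf I$ and $0<|\Im\omega|\le s$, we have $G_{\sa\sbb}(\omega)\prec s/|\Im\omega|$.
\end{theorem}

For a smooth function $\zeta$ of $Z$, write $\zeta\prec_*\Lambda$ if $\zeta$ and its partial derivatives of each fixed order are $O_\prec(\Lambda)$, uniformly over $Z\in\mathcal M_k$ for each fixed $k$. For matrices this is meant entrywise.

\begin{lemma}\label{lemF}
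For every test function $f$ we have $F_f\prec_*1$, $B_f\prec_*1$ and $Q_f\prec_*s/w$. Moreover, with the test function $\tilde f(u)=\ell^{-1}(e^{\ell u_1}-1)f(u)$,
\begin{equation}\label{loc}
HA_f-\phi Q_f-\phi\ell\,Q_{\tilde f}\prec_*N^{-1}.
\end{equation}
\end{lemma}

Now let $Y$ have i.i.d.\ entries with a symmetric admissible law $\mu$. Let $\mathbf e_{ij}$ be the matrix units, and put
\[
\Gamma_f(S)=\E F_f(Y+S),\qquad x=\lambda-\phi-\phi^{-1},\qquad\gamma(u)=\int_0^{u^2}\frac{\mathrm d\tau}{1-x\tau+\tau^2}.
\]
At the lower edge $x\to-2$, and at the upper edge $R\to0$. In both cases $\gamma$ is bounded in $C^4[-R,R]$. The next theorem is our main technical tool.

\begin{theorem}[Response formula]\label{thmR}
There are functions $\gamma_1,\gamma_2$ on $[-R,R]$, which do not depend on $f$, such that in the norm of $C^4[-R,R]$
\begin{gather*}
\Gamma_f(u\mathbf e_{11})=\Gamma_f(0)+\Delta\gamma_1(u)\Gamma_{f'}(0)+\Delta^2\gamma_2(u)\Gamma_{f''}(0)+O_\prec(N^{-1}),\\
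\gamma_1=\gamma+O_\prec(\varrho),\qquad\gamma_2=\tfrac12\gamma^2+O_\prec(\varrho).
\end{gather*}
The function $\gamma_1$ depends continuously on $c$ and, in total variation, on $\mu$.
\end{theorem}

\section{Universality of eigenvalues at the edges}\label{s4}

\subsection{Three comparison lemmas}

\begin{lemma}[Removing odd moments]\label{lemsym}
Let $Y\in\mathcal M_0$, and let $Y'$ be obtained by multiplying its entries by independent uniform signs. Then $\E F_f(Y)-\E F_f(Y')\prec\varrho^2$.
\end{lemma}

\begin{proof}
View the positions $e=(i,j)$ as the edges of the complete bipartite graph. Let $\mu_e$ be the law of $y_e$ and $\check\mu_e$ its reflection. For $\mathbf t\in[-1,1]^{M\times N}$, let $\Psi(\mathbf t)$ be the expectation of $F_f$ when the entry $e$ has law $\frac{1+t_e}2\mu_e+\frac{1-t_e}2\check\mu_e$. This function is affine in each $t_e$. For a set $\mathcal E$ of edges put $\Psi_{\mathcal E}=(\prod_{e\in\mathcal E}\partial_{t_e})\Psi$. The quantity to be estimated is at most $\sum_e\|\Psi_{\{e\}}\|_\infty$.

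By Taylor's formula and the Cauchy--Schwarz inequality,
\[
\Bigl|\int g\dd(\mu_e-\check\mu_e)\Bigr|\le C\Bigl(\bigl|\E[y_e;|y_e|\le1]\bigr|+\E\min(|y_e|^3,1)\Bigr)\|g\|_{C^3}\le C\tau\|g\|_{C^3},
\]
where $\tau=\sqrt{s\varrho/M}$. Apply this in each variable of $\mathcal E$. Lemma~\ref{lemF} then gives $\|\Psi_{\mathcal E}\|_\infty\prec\tau^{|\mathcal E|}$ for bounded $|\mathcal E|$.

Changing the sign of a row or a column does not change $F_f$. So if a vertex $\sa$ has odd degree in $\mathcal E$, then $\Psi_{\mathcal E}$ is odd in the variables $(t_e)_{e\ni\sa}$, and it vanishes when they all do. Hence
\[
\|\Psi_{\mathcal E}\|_\infty\le\sum_{e\ni\sa,\ e\notin\mathcal E}\|\Psi_{\mathcal E\cup\{e\}}\|_\infty .
\]
Regard a single edge as a trail that starts at its column. Apply the last inequality repeatedly at the end of the trail, until the trail closes or has $2m$ edges. There are at most $(MN)^j$ closed trails of length $2j$, necessarily with $j\ge2$, and at most $N(MN)^m$ trails of length $2m$. Since $MN\tau^2=\varrho/\phi\le\varrho$, the total is $O_\prec(\varrho^2+N\varrho^m)$. Take $m$ large and fixed.
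\end{proof}

\begin{lemma}[Averaging the laws]\label{lemavg}
Let $Y\in\mathcal M_0$ have symmetric entry laws $\mu_e$. Let $Y'$ have i.i.d.\ entries with law $\bar\mu=(MN)^{-1}\sum_e\mu_e$. Then $\E F_f(Y)-\E F_f(Y')\prec N\varrho^2$.
\end{lemma}

\begin{proof}
Give the entry $e$ the law $(1-t)\bar\mu+t\mu_e$. Let $g_e(u)$ be the expectation of $F_f$ with that entry set to $u$. The derivative of $\E F_f$ in $t$ is
\[
\sum_e\int g_e\dd(\mu_e-\bar\mu)=\sum_e\int(g_e-g_{(1,1)})\dd(\mu_e-\bar\mu).
\]
Exchanging two rows and two columns moves $e$ to $(1,1)$ and changes the laws at $O(M)$ positions. Replace these laws one at a time. By \eqref{T1} and Lemma~\ref{lemF}, $\|g_e-g_{(1,1)}\|_{C^4}\prec\varrho$. A second use of \eqref{T1} finishes the proof.
\end{proof}

\begin{lemma}[Interpolation]\label{lemflow}
Let $\mu_0,\mu_1$ be symmetric and admissible. Let $\E_t$ refer to i.i.d.\ entries with law $\mu_t=(1-t)\mu_0+t\mu_1$. Then
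\begin{equation}\label{flow}
\frac{\mathrm d}{\mathrm dt}\E_tF_f=\frac{\beta_1}\ell\E_tF_{f'}+\frac{\beta_2}{\ell^2}\E_tF_{f''}+O_\prec(\varrho),
\end{equation}
where, with $\gamma_1,\gamma_2$ associated with $\mu_t$ and $c$,
\[
\beta_1(t,c)=\frac1s\int\gamma_1\dd(\mu_1-\mu_0)=O\Bigl(\frac\varrho\phi\Bigr),\qquad
\beta_2(t,c)=\int\gamma_2\dd(\mu_1-\mu_0)=O\Bigl(\frac\varrho M\Bigr).
\]
\end{lemma}

\begin{proof}
The derivative equals $MN\int g\dd(\mu_1-\mu_0)$, where $g(u)$ is the expectation of $F_f$ with the entry $(1,1)$ set to $u$. By \eqref{T1}, this linear functional of $g$ has norm $O(N\varrho)$ on $C^4[-R,R]$. Since $\Gamma_f(u\mathbf e_{11})=\int g(u+u')\mu_t(\mathrm du')$, the same bound \eqref{T1} gives $g(u)=\Gamma_f(u\mathbf e_{11})+O_\prec(s)$ in $C^4$. Now insert Theorem~\ref{thmR}, and use $s\le1/N$ and $MNs^2=1$.
\end{proof}

In the next two proofs, $\mu_0$ is the law of $\sqrt s\,\mathfrak g\,\mathbf 1(\sqrt s|\mathfrak g|\le R)$. It is admissible once $\varrho\ge C/N$. The corresponding matrix equals $\sqrt sW$ with probability $1-o(1)$.

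\subsection{Proof of Theorem \ref{thm1}}

Let $y_{ij}=\sqrt s\,\xi_{ij}$. For each $\delta>0$,
\[
\sum_{i,j}\PP(|y_{ij}|>\delta)\le\delta^{-4}\max_{i,j}\E\bigl[\xi_{ij}^4;|\xi_{ij}|>\delta s^{-1/2}\bigr]\to0 .
\]
So $R$ can be chosen such that no $|y_{ij}|$ exceeds $R$, with probability $1-o(1)$. The laws of $y_{ij}\mathbf 1(|y_{ij}|\le R)$ are admissible with $\varrho=C(\log N)^3/N$. Take $\ell=w$ and $c=\log(sE_\pm)$. By Lemmas~\ref{lemsym} and~\ref{lemavg} we may replace these laws by a single symmetric law $\mu_1$. In \eqref{flow} we then have $\beta_1\prec s$ and $\beta_2\prec s^2$, so the right side is $O_\prec(N^{-1/3})$. Together with \eqref{approx} this proves the first assertion.

For the converse, fix $N$ and let $M\to\infty$. The squared Hilbert--Schmidt norm of the off-diagonal part of $X^TX$ has mean at most $N^2M$. Thus every eigenvalue is within $O_\PP(\sqrt M)$ of a diagonal entry. Let $\zeta$ be the difference of two independent copies of $\xi^2$, so that $\E\zeta^2=\infty$. Esseen's concentration inequality \cite{Es} gives, for each $L$,
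\[
\PP\bigl(|(X^TX)_{jj}-M|\le L\sqrt M\bigr)\le C\bigl(\E\min(\zeta^2/L^2,M)\bigr)^{-1/2}\to0 .
\]
Hence $|\lambda_j(X)-M|/\sqrt M\to\infty$ in probability for all $j$. As $E_\pm=M+O(\sqrt M)$ and $w_\pm=O(M^{-1/2})$, we get $|\chi_1^\pm(X)|\to\infty$ in probability. It remains to choose $M(N)$ large enough for each $N$. \qed

\subsection{Proof of Theorem \ref{thm2}}

Put $\rho=\phi r\le N^{-\varepsilon}$. We have $v\le sr\le1/M$, so $\ell=w+\sqrt v$ is in the permitted range. Jensen's inequality gives $r\ge s/2$, that is, $\rho\ge1/(2N)$.

\emph{Step 1: truncation and normalization.} We may assume that $\PP(|y|>R/2)=o(s^2)$. At the lower edge this follows from \eqref{tail} and Markov's inequality. At the upper edge it follows from \eqref{noout}, if $R\to0$ slowly enough. So we may replace $y$ by $\hat y=y\mathbf 1(|y|\le R/2)$. Define
\[
\sigma^2=s^{-1}\E[\hat y^2;|\hat y|\le1],\qquad\tilde y=\hat y/\sigma,\qquad\mathsf m=\E\min(y^4,|y|).
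\]
Then $0\le1-\sigma^2\le2r+o(s)\le Cr$. Using $\E y=0$, we find
\begin{align*}
\bigl|\E[\tilde y;|\tilde y|\le1]\bigr|&\le C\,\E\bigl[|y|;|y|>\min(\sigma,R/2)\bigr]\le C\mathsf m+o(s^2),\\
\bigl|\E[\tilde y^2;|\tilde y|\le1]-s\bigr|&=\E[\tilde y^2;\sigma<|\hat y|\le1]\le C\mathsf m .
\end{align*}
Hence the law of $\tilde y$ is admissible with $\varrho=C(M\mathsf m+N^{-1})$. Since $\min(y^4,|y|)^2=\min(y^4,y^2)\min(y^4,1)$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{rho}
\varrho\le C\rho,\qquad\varrho^2/M\le C(\rho v+s^2/N).
\end{equation}
By Lemma~\ref{lemsym} we may replace the law of $\tilde y$ by the law $\mu_1$ of $\pm\tilde y$.

\emph{Step 2: the coefficients.} At both edges $\gamma(u)=(1+o(1))u^2/(1+u^2)$ uniformly on $[-R,R]$. By Theorem~\ref{thmR}, \eqref{T1} and \eqref{rho},
\begin{equation}\label{b2}
\beta_2=\frac12\int\gamma^2\dd(\mu_1-\mu_0)+O_\prec(\varrho^2/M)=\frac v2+o(v)+O(s^2)=\frac v2+o(\ell^2).
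\end{equation}
At the lower edge we have, more precisely,
\[
\gamma(u/\sigma)=\sigma^{-2}\frac{u^2}{1+u^2}+o(1)\min(u^4,1).
\]
Also $s^{-1}\E[y^2/(1+y^2)]=1-r$, $s^{-1}\int\gamma\dd\mu_0=1+O(s)$, and $\varrho^2/\phi\le C\rho r$. So at the lower edge
\begin{equation}\label{b1}
\beta_1=\sigma^{-2}(1-r)-1+o(r)+O(s).
\end{equation}
These estimates are uniform in $t$ and in the center $c$.

\emph{Step 3: moving the center.} The function $\beta_1$ is continuous and is $O(\rho/\phi)$. By Peano's theorem, the equation $\dot c=\beta_1(t,c)$, $c(0)=\log(sE_\pm)$, has a solution on $[0,1]$ whose values are centers. Put
\[
b=c(1)-c(0)+\log\sigma^2 .
\]
Then $b=O(r)$. At the lower edge \eqref{b1} gives $b=-r+o(r)+O(s)$.

Fix $f\in C_c^\infty(\R^K)$, a smooth cutoff $\Xi$ of compact support with $\Xi=1$ on $[-1,1]$, and a large constant $L$. Consider the test functions
\[
f^t(u)=\Xi(u_1/L)\,\E f\Bigl(u_1+\frac{\sqrt{(1-t)v}}\ell\,\mathfrak g,\,u_2,\dots,u_K\Bigr).
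\]
They satisfy $\|\partial_tf^t+\frac v{2\ell^2}(f^t)''\|_\infty\le C/L$. Form $F_{f^t}$ with the center $c(t)$. By \eqref{dil}, the motion of the center cancels the first term in \eqref{flow}. By \eqref{b2} and \eqref{approx}, what is left is
\[
\Bigl|\frac{\mathrm d}{\mathrm dt}\E_tF_{f^t}\Bigr|\le\frac CL+o(1).
\]
By \eqref{approx} again, $\E_1F_{f^1}$ is the expectation of $f$ at the left side of \eqref{joint}, up to $o(1)$. Likewise $\E_0F_{f^0}$ is the expectation of $f$ at the right side, up to $C/L+o(1)$. Let $N\to\infty$ and then $L\to\infty$. \qed

\subsection{Proof of Corollary \ref{cor}}

Condition \eqref{tail} holds. We have $w\asymp(1+a)^{-2/3}$, $r\asymp\E[\xi^2\min(\xi^2/N,1)]$ and $v\asymp\E\min(\xi^4/N^2,1)$. So the two conditions read $r=o(w)$ and $v=o(w^2)$. Since $v\le sr$ and $s=o(w)$, the first implies the second, and sufficiency follows from Theorem~\ref{thm2}.

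Conversely, suppose that $\chi_1(X)-b_N\simeq\chi_1(W)$. Pass to a subsequence along which $\chi_1(W)$ converges in law to some $\chi$ and $\sqrt v/w\to\varsigma\in[0,\infty]$. If $\varsigma=\infty$, then $w(\chi_1(X)-b_N)/\ell\to0$, whereas by \eqref{joint} a translate of this variable converges to $\mathfrak g$. This is impossible. If $\varsigma<\infty$, then $\chi_1(X)-b/w$ converges to $\chi+\varsigma\mathfrak g$. Comparing the moduli of the characteristic functions gives $\varsigma=0$, and then $b/w-b_N\to0$. This proves necessity in (ii). Taking $b_N=0$ proves it in (i).

The last statement follows by putting $t=\sqrt N$ and writing the two expectations as integrals of the tail. One uses $2<2+4\vartheta/3<4$ and $0<8\vartheta/3<4$. \qed

\section{Universality at the hard edge}\label{s5}

In this section $\xi$ is a fixed variable satisfying \eqref{moments}. We may assume that $a=M-N$ is fixed. Let $\mathbf z\in\R^n$ have i.i.d.\ coordinates distributed as $\xi$. We use two known estimates.
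\begin{itemize}
\item[(D1)] Fix $d\ge1$, and let $D$ be the distance from $\mathbf z$ to the span of $n-d$ independent copies of $\mathbf z$. Then $\PP(D\le t)\le Ct^d+e^{-cn}$ for all $t\ge0$. This is \cite[Theorem 1.1]{Fe}, applied to a constant multiple of $\xi$. That theorem extends results of Rudelson and Vershynin and of Livshyts.
\item[(D2)] If a deterministic nonzero subspace has codimension $d\ge n^{0.99}$, its distance from $\mathbf z$ is at least $\sqrt d/2$ with probability $1-O(\exp(-n^{0.01}))$. This is \cite[Proposition 5.1]{TVK}.
\end{itemize}
By (D1), $X$ has full rank with probability $1-o(1)$, and we work on this event. Let $\mathbf r_1,\dots,\mathbf r_N\in\R^M$ be the rows of $(X^TX)^{-1}X^T$. Their Gram matrix is $(X^TX)^{-1}$, and $1/|\mathbf r_j|$ is the distance from the $j$th column of $X$ to the span of the others.

\begin{lemma}[Uniform integrability]\label{lemUI}
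For every $\varepsilon>0$,
\begin{equation}\label{UI}
\lim_{L\to\infty}\limsup_{N\to\infty}\PP\Bigl(\frac1N\sum_j|\mathbf r_j|^2\,\mathbf 1(|\mathbf r_j|^2>L)>\varepsilon\Bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $a\ge2$. Then (D1) with $d=a+1$ gives $\PP(|\mathbf r_j|^2>u)\le Cu^{-3/2}+e^{-cN}$ for $u\ge1$. So $\max_j|\mathbf r_j|^2\le N$ with probability $1-o(1)$, and $\E[|\mathbf r_j|^2;L<|\mathbf r_j|^2\le N]\le CL^{-1/2}+o(1)$. This proves \eqref{UI}.

To pass from $a\ge1$ to $a-1$, append an independent column $\mathbf z$ to $X$. Let $D$ be its distance from the span of the old columns; by (D1), $1/D$ is tight. By block inversion the new rows satisfy
\[
|\mathbf r_j'|^2=|\mathbf r_j|^2+D^{-2}\langle\mathbf r_j,\mathbf z\rangle^2\quad(j\le N),\qquad|\mathbf r'_{N+1}|^2=D^{-2}.
\]
Property \eqref{UI} of a nonnegative array is preserved by sums and by tight common factors. It therefore suffices to check it for the array $\langle\mathbf r_j,\mathbf z\rangle^2$. The variables $\langle\mathbf e,\mathbf z\rangle^2$ with $|\mathbf e|=1$ are uniformly integrable, as one sees by splitting $\xi$ into a bounded centered part and a centered part of small variance. Thus, with some deterministic $\delta_L\to0$,
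\[
\E_{\mathbf z}\bigl[\langle\mathbf r_j,\mathbf z\rangle^2;\langle\mathbf r_j,\mathbf z\rangle^2>L^2\bigr]\le|\mathbf r_j|^2\mathbf 1(|\mathbf r_j|^2>L)+\delta_L|\mathbf r_j|^2 .
\]
Average over $j$, and note that \eqref{UI} makes $N^{-1}\sum_j|\mathbf r_j|^2$ tight.
\end{proof}

\begin{lemma}[Corners of the inverse]\label{lemcorner}
For fixed $m$, the matrix $(\langle\mathbf r_j,\mathbf r_l\rangle)_{j,l\le m}$ converges in law to $(W_m^TW_m)^{-1}$, where $W_m$ is an $(m+a)\times m$ standard Gaussian matrix.
\end{lemma}

\begin{proof}
Write $X=(X_1,X_2)$, where $X_1$ has $m$ columns. Let $\Pi$ be the projection onto the orthogonal complement of the columns of $X_2$; it has rank $m+a$. The matrix in question is $(X_1^T\Pi X_1)^{-1}$. By Lindeberg's central limit theorem, applied conditionally on $X_2$, it suffices to show that $\max_i\Pi_{ii}\to0$ in probability.

Let $\mathbf x_i$ be the $i$th row of $X_2$, and let $H_i=X_2^TX_2-\mathbf x_i\mathbf x_i^T$. For small $\delta>0$,
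\[
\Pi_{ii}\le\delta^2N\bigl[(X_2X_2^T+\delta^2N)^{-1}\bigr]_{ii}=\frac1{1+\mathbf x_i^T(H_i+\delta^2N)^{-1}\mathbf x_i}.
\]
By the Marchenko--Pastur law, with probability $1-o(1)$ the matrix $X_2^TX_2$ has at least $\delta N/2$ eigenvalues below $\delta^2N$. Then so does every $H_i$. By (D2) and a union bound, with probability $1-o(1)$ the projection of each $\mathbf x_i$ on the lowest $\lceil\delta N/2\rceil$ eigenvectors of $H_i$ has squared norm at least $\delta N/8$. On these events $\max_i\Pi_{ii}\le16\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The nonzero eigenvalues of $N^{-1}\sum_j\mathbf r_j\mathbf r_j^T$ are the numbers $1/(N\lambda_j(X))$. Let $\mathcal J$ be a uniformly random subset of $\{1,\dots,N\}$ of size $m$. Treating separately the terms with $|\mathbf r_j|^2\le L$, by their variance, we get
\[
\E_{\mathcal J}\Bigl\|\frac1m\sum_{j\in\mathcal J}\mathbf r_j\mathbf r_j^T-\frac1N\sum_j\mathbf r_j\mathbf r_j^T\Bigr\|_{\mathrm{HS}}\le\frac L{\sqrt m}+\frac2N\sum_j|\mathbf r_j|^2\mathbf 1(|\mathbf r_j|^2>L).
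\]
By Lemma~\ref{lemUI}, the top $K$ eigenvalues of the two matrices differ by an amount that tends to zero in probability, as $N\to\infty$ and then $m\to\infty$. By exchangeability and Lemma~\ref{lemcorner}, those of the sampled matrix have, for fixed $m$, a limit law that does not depend on $\xi$. The same argument applies to $W$. Hence $(1/(N\lambda_j(X)))_{j\le K}$ has the same limit as in the Gaussian case.
\end{proof}

\section{A priori bound for the Green function}\label{s6}

\subsection{Outline and elementary estimates}

We prove Theorem~\ref{thmG} by lowering $\Im\omega$ in finitely many steps. At each step we apply the Schur complement formula to a whole cluster of large entries. This produces an approximate quadratic equation. Either of its roots gives the required bound, so no stability analysis is needed.

By conjugation we may assume $\omega=\omega_1+i\eta/\phi$, with $\omega_1\in\mathbf I$ and $0<\eta\le\phi$. In this section $x=x(\omega)=x(\omega_1)+2i\eta\omega_1-\eta^2/\phi$. Put
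\[
\mathfrak p=\phi\omega-\frac{\phi-\phi^{-1}}\omega=\frac{x+2/\phi}\omega .
\]
Then $|\mathfrak p|\le C(1+\eta)$. To see this, use \eqref{scales}, with the first expression for $\phi\le2$ and the second for $\phi\ge2$.

We write $G^{(\T)}$ for the Green function with the vertices in $\T$ removed. The rest of this subsection also applies to such minors, when $|\T|$ is bounded. The blocks of $G$ are
\begin{equation}\label{blocks}
G^{cc}=\omega(H-\phi\omega^2)^{-1},\qquad G^{rc}=\omega^{-1}ZG^{cc},\qquad G^{rr}=-\omega^{-1}+\omega^{-2}ZG^{cc}Z^T .
\end{equation}
Also $G=J(J\mathcal ZJ-\omega)^{-1}J$ with $J=\operatorname{diag}(I_M,\phi^{-1/2}I_N)$. Hence $\|G\|\le\phi/\eta$ and $\|G^{cc}\|\le1/\eta$. The rows of $Z\in\mathcal M_k$ have norm $O(N^{3/2})$. Using \eqref{blocks} when $\phi\ge2$, we get
\begin{equation}\label{crude}
|G_{\sa\sbb}|\le C\min(\phi/\eta,\,1+N^3/\eta).
\end{equation}
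The spectral theorem gives, for $\eta\le\eta'$,
\begin{equation}\label{ward}
s\sum_{\sbb}|G_{\sa\sbb}|^2\le\frac{\Im G_{\sa\sa}}{N\eta},\qquad
|G_{\sa\sbb}(\eta)|\le|G_{\sa\sbb}(\eta')|+\frac{\eta'}\eta\sqrt{\Im G_{\sa\sa}(\eta')\,\Im G_{\sbb\sbb}(\eta')}.
\end{equation}
For the second bound, note that $|\partial_\eta G_{\sa\sbb}|\le\eta^{-1}(\Im G_{\sa\sa}\Im G_{\sbb\sbb})^{1/2}$ and that $\eta\Im G_{\sa\sa}$ increases in $\eta$.

Below, $i$ denotes a row and $j$ a column. Put
\[
m=\frac1N\sum_jG_{jj},\qquad d_1=\omega+m/\phi,\qquad d_2=\mathfrak p+m .
\]
By \eqref{blocks}, $\sum_iG_{ii}=\phi Nm-(M'-N')/\omega$, where $M'\times N'$ is the size of the matrix or minor. By interlacing, removing a vertex changes $\Tr(J\mathcal ZJ-\omega)^{-1}=\sum_iG_{ii}+\phi Nm$ by $O(\phi/\eta)$. Therefore, for bounded $|\T|$,
\begin{equation}\label{traces}
\omega+s\sum_jG^{(\T)}_{jj}=d_1+O\Bigl(\frac1{N\eta}\Bigr),\qquad
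\phi\omega+s\sum_iG^{(\T)}_{ii}=d_2+O\Bigl(\frac1{N\eta}\Bigr).
\end{equation}

Let $q=N^{\varepsilon_0/8}$. Call an entry \emph{large} if it exceeds $1/q$ in absolute value or is one of the $k$ constant entries. An admissible entry is large with probability at most $q^{-4}/M$. Conditioned on not being large, it satisfies
\begin{equation}\label{small}
|y|\le1/q,\qquad|\E y|+|\E y^2-s|+\E y^4\le Cq^{-4}/M .
\end{equation}

\begin{lemma}[Large deviations]\label{lemLD}
Let $(y_\scc)$ and $(y'_\sd)$ be independent variables satisfying \eqref{small}, at most $M$ in each family. Let $(g_{\scc\sd})$ be independent of them, with
\[
g_{\scc\sd}\prec\Lambda,\qquad s\sum_\sd|g_{\scc\sd}|^2\prec\Lambda^2,\qquad s\sum_\scc|g_{\scc\sd}|^2\prec\Lambda^2,\qquad s^2\sum_{\scc,\sd}|g_{\scc\sd}|^2\prec\Upsilon^2 .
\]
Then $\sum y_\scc g_{\scc\sd}y'_\sd\prec\Upsilon+\Lambda/q$. If $g$ is square, the same bound holds for $\sum y_\scc g_{\scc\sd}y_\sd-s\sum g_{\scc\scc}$.
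\end{lemma}

\begin{proof}
For $p\ge4$ we have $\E|y_\scc|^p\le Cq^{-p}/M$. Let $\mathbf v_\scc$ be vectors in a Hilbert space, independent of $(y_\scc)$. Rosenthal's inequality for the centered variables, and the triangle inequality for the means, give
\[
\Bigl\|\sum y_\scc\mathbf v_\scc\Bigr\|_{L^p}\le C_p\Bigl\|\Bigl(s\sum|\mathbf v_\scc|^2\Bigr)^{1/2}\Bigr\|_{L^p}+\frac{C_p}q\max_\scc\|\mathbf v_\scc\|_{L^p}.
\]
Apply this in $y$, and then in $y'$ to each of the two resulting terms. This proves the first claim. The sum over $\scc\ne\sd$ in the second is four times the average, over all subsets $\mathcal A$ of the indices, of the sums over $\scc\in\mathcal A$, $\sd\notin\mathcal A$. The first claim applies to each of these. Finally $\sum(y_\scc^2-s)g_{\scc\scc}\prec\Lambda/q^2$, by Rosenthal's inequality and \eqref{small}.
\end{proof}

\subsection{Proof of Theorem \ref{thmG}}

Let $\mathbf P(\eta)$ be the following statement: for every fixed $k$, all entries of $G^{(\T_0)}(\omega_1+i\eta/\phi)$ are $O_\prec(1)$, uniformly over $Z\in\mathcal M_k$, $|\T_0|\le k$ and $\omega_1\in\mathbf I$. By \eqref{crude}, it holds for $\eta=\min(\phi,N^3)$. Fix $0<\delta\le\varepsilon_0/40$. We show that
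\[
\mathbf P(\eta')\text{ implies }\mathbf P(\eta)\qquad\text{if }N^{-1+10\delta}\le\eta\le\eta'\le N^\delta\eta .
\]
Finitely many such steps reach $\eta=N^{-1+10\delta}$. The theorem then follows from \eqref{ward}, since $\delta$ is arbitrary and $1/(N\eta)=s/\Im\omega$.

Assume $\mathbf P(\eta')$. By \eqref{ward}, at the scale $\eta$ the Green function entries of all minors with boundedly many vertices removed are $O_\prec(N^\delta)$. Fix $\T_0$ and omit it from the notation.

\emph{Step 1: clusters.} Given $\sa,\sbb$, let $\T$ be the union of their connected components in the graph of large entries. The probability that a given vertex lies in a tree of $n$ large admissible entries is at most $C_nq^{-4n}$. There are at most $k$ other large entries. So for each $D$ there is a constant $L$ with $\PP(|\T|>L)=O(N^{-D})$.

Condition on the value of $\T$, where $|\T|\le L$. This does not affect the minor with $\T$ removed. The entries between $\T$ and its complement remain independent, are independent of that minor, and satisfy \eqref{small}. By \eqref{ward} and \eqref{traces},
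\[
s^2\sum_{\scc,\sd}|G^{(\T)}_{\scc\sd}|^2\le\frac s{N\eta}\sum_\scc\Im G^{(\T)}_{\scc\scc}\prec\frac{N^\delta+\eta}{N\eta}\le2N^{-9\delta}.
\]
Thus Lemma~\ref{lemLD} applies to the blocks of $G^{(\T)}$, with $\Lambda=N^\delta$ and $\Upsilon=N^{-4\delta}$. The Schur complement formula and \eqref{traces} give, with high probability,
\begin{equation}\label{schur}
(G_{\T\T})^{-1}=\begin{pmatrix}-d_1&Z_\T\\Z_\T^T&-d_2\end{pmatrix}+O(N^{-3\delta}).
\end{equation}
Here $Z_\T$ is the submatrix of $Z$ on the rows and columns in $\T$.

\emph{Step 2: the self-consistent equation.} Put $\kappa=d_1d_2$. We claim that, with high probability,
\begin{equation}\label{kappa}
1+|d_1|+|d_2|\le C|\kappa|,\qquad|\kappa|+\tau^2\le C|\kappa-\tau^2| .
\end{equation}
The second bound is claimed for all real $\tau$ at the lower edge, and for $\tau=o(1)$ at the upper edge.

Let $C_0$ be a large constant, and suppose first that $\eta\ge C_0$. Then $\phi\ge C_0$, $\omega_1\ge1/2$ and $|m|\le1/\eta$. So $d_1=O(1)$, $d_2=O(\eta)$ and $\kappa=\omega d_2+md_2/\phi=x+O(1)$. Since $\eta\le\Im x\le|x|\le C\eta$, \eqref{kappa} follows.

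Now let $\eta\le C_0$. If the column $j$ has no large entry, \eqref{schur} with $\T=\{j\}$ gives $|d_2G_{jj}+1|\le N^{-\delta}$ with high probability. By Chernoff's bound, the number of other columns is at most $Nq^{-3}$ with high probability, and for these $|d_2G_{jj}|\le N^{3\delta}$. Averaging over $j$ gives
\[
m(\mathfrak p+m)+1=md_2+1=o(1).
\]
As $\mathfrak p$ is bounded, so are $m$, $d_1$ and $d_2$. Also $\omega d_2=\kappa+1/\phi+o(1)$. Multiply the equation $d_2^2-\mathfrak pd_2+1=o(1)$ by $\omega^2$, and substitute $\omega\mathfrak p=x+2/\phi$ and $\omega^2=1+x/\phi+\phi^{-2}$. The result is
\[
\kappa^2-x\kappa+1=o(1).
\]
Hence $|\kappa|\asymp1$, which settles the upper edge. At the lower edge $\Re(\kappa+\kappa^{-1})=\Re x+o(1)<0$, so $\Re\kappa<0$. This proves \eqref{kappa}.

\emph{Step 3: conclusion.} By the singular value decomposition of $Z_\T$, the matrix displayed in \eqref{schur} splits into scalars $-d_1$, $-d_2$ and $2\times2$ blocks. The inverse of the block belonging to a singular value $\tau$ is
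\[
-\frac1{\kappa-\tau^2}\begin{pmatrix}d_2&\tau\\\tau&d_1\end{pmatrix}.
\]
At the upper edge $\tau\le LkR\to0$. By \eqref{kappa}, all these inverses are bounded, as are $1/d_1=d_2/\kappa$ and $1/d_2=d_1/\kappa$. So $|G_{\sa\sbb}|\le C$ with probability $1-O(N^{-D})$. As $D$ is arbitrary, \eqref{crude} gives $\mathbf P(\eta)$. \qed

\subsection{Proof of Lemma \ref{lemF}}

Let $\Omega=(H/\phi)^{1/2}$ and $\varsigma=\theta\omega_*=s/\log N$. Call $\psi$ a \emph{bump} if it is supported in a subinterval of $\mathbf I$ of length $O(\varsigma)$ and $|\psi^{(n)}|\le C_n\varsigma^{-n}$ for all $n\ge0$. For any fixed $n$, a bump has an extension $\tilde\psi$ supported in $\operatorname{supp}\psi+i[-\varsigma,\varsigma]$ with $|\bar\partial\tilde\psi|\le C\varsigma^{-1}(|\Im\omega|/\varsigma)^n$. We have $2\phi G^{cc}=(\Omega-\omega)^{-1}-(\Omega+\omega)^{-1}$, and the last term is holomorphic for $\Re\omega>0$. So the Helffer--Sj\"ostrand formula reads
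\[
\psi(\Omega)=\frac{2\phi}\pi\int\bar\partial\tilde\psi\;G^{cc}\dd^2\omega,\qquad
Z\psi(\Omega)=\frac{2\phi}\pi\int\bar\partial\tilde\psi\;\omega G^{rc}\dd^2\omega .
\]
Since $\partial G_{\sa\sbb}/\partial Z_{ij}=-G_{\sa i}G_{j\sbb}-G_{\sa j}G_{i\sbb}$, Theorem~\ref{thmG} and $\phi s=1/N$ give
\begin{equation}\label{bump}
\psi(\Omega)\prec_*1/N,\qquad Z\psi(\Omega)\prec_*\omega_*/N .
\end{equation}
For $t$ in the support of $f_c$ we have $\theta\lambda\,h'_{t_\nu}(H)=\psi(\Omega)$ for a bump $\psi$. Also $N\theta\lambda\asymp\omega_*/\log N$. Hence
\[
h'_{t_\nu}(H)\prec_*(N\theta\lambda)^{-1},\qquad\nabla_Z\Tr h_{t_\nu}(H)=2Zh'_{t_\nu}(H)\prec_*1,\qquad J_\nu(t)\prec_*1 .
\]
The function $J_\nu(t)$ and all its derivatives in $Z$ vanish unless $|t_\nu-\log\lambda_{j_\nu}(Z)|\le\theta$. For the measure $w^{-K}\mathrm dt$ on the support of $f_c$, this random set has mass $O(\theta/w)$, and the total mass is $O(\ell/w)$. By H\"older's inequality, the integral over it of any $\zeta_t$ has $L^p$ norm at most
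\[
C\frac\theta w\Bigl(\frac\ell\theta\Bigr)^{1/p}\sup_t\|\zeta_t\|_{L^p}.
\]
Since $\ell/\theta\le N$ and $p$ may be taken large, the integration in \eqref{defA} contributes a factor $O_\prec(\theta/w)$. Thus $A_f\prec_*(Nw\lambda)^{-1}$ and $B_f\prec_*\theta/w$. With \eqref{approx}, this proves the first three bounds.

For \eqref{loc}, note that $\lambda\ell\tilde f_c(t)=(e^{t_1}-\lambda)f_c(t)$. Hence $\lambda\Phi_f+\lambda\ell\Phi_{\tilde f}=e^{t_1}\Phi_f+O(\lambda w^{1-K})$, where the error is deterministic. So the left side of \eqref{loc} is given by \eqref{defA}, with $\Phi_f$ replaced by $(H-e^{t_1})\Phi_f+O(\lambda w^{1-K})$. Since $|t_\nu-t_1|\le Cw$, both $(H-e^{t_1})h'_{t_\nu}(H)$ and $\lambda w\,h'_{t_\nu}(H)$ have the form $(w/\theta)\psi(\Omega)$ for a bump $\psi$. Now \eqref{bump} gives \eqref{loc}. \qed

\section{Proof of the response formula}\label{s7}

Here $x=\lambda-\phi-\phi^{-1}$ again, and $Y$ has i.i.d.\ entries with the symmetric admissible law $\mu$. For a function $\zeta$ of $Z$ put $\bar\zeta(S)=\E\zeta(Y+S)$, and let $\partial_{ij}$ denote the derivative in the entry $(i,j)$.

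Let $\cS_k$ be the set of matrices supported in the upper left $k\times k$ corner, with entries in $[-kR,kR]$. We identify them with $k\times k$ matrices. We write $\cO(\Lambda)$ for a function that is $O_\prec(\Lambda)$ in $C^n(\cS_k)$ for all fixed $n$ and $k$. Conditioning on the corner shows that $\zeta\prec_*\Lambda$ implies $\bar\zeta=\cO(\Lambda)$. A linear operator from functions on $\cS_{k'}$ to functions on $\cS_k$ has \emph{size} $\Lambda$ if for each $n$ there is an $n'$ such that its norm from $C^{n'}$ to $C^n$ is $O_\prec(\Lambda)$.

\subsection{Integration by parts}

Define
\[
(\cR_{ij}g)(S)=\int u\,g(S+u\mathbf e_{ij})\,\mu(\mathrm du)-s\,\partial_{ij}g(S).
\]
If $i,j\le k+1$, then by \eqref{T2} this operator has size $\varrho/M$ from $\cS_{k+1}$ to $\cS_k$.

\begin{lemma}\label{lemIBP}
If $\zeta\prec_*1$, then uniformly in $i\le M$ and $j\le N$,
\[
\overline{Z_{ij}\zeta}=S_{ij}\bar\zeta+s\,\partial_{ij}\bar\zeta+\cR_{ij}\bar\zeta+\cO(s^2).
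\]
\end{lemma}

\begin{proof}
Let $g(u)$ be the expectation of $\zeta(Y+S)$ with $y_{ij}$ set to $u$, and let
\[
\hat g(u)=\bar\zeta(S+u\mathbf e_{ij})=\int g(u+u')\mu(\mathrm du').
\]
The error in the claimed identity is exactly $\int u(g-\hat g)\dd\mu$. By \eqref{T1}, $\|g-\hat g\|_{C^3}\prec s$. So by \eqref{T2} the error is $O_\prec(s^2)$. Its derivatives in $S$ are the same expression for the derivatives of $\zeta$.
\end{proof}

\subsection{A closed system of equations}

Let $\Lambda\ge1/N$ be a number such that
\begin{equation}\label{Lam}
\phi\ell\,(\bar Q_g)_{jl}=\cO(\Lambda)\qquad\text{for all test functions $g$ and all fixed $j,l$}.
\end{equation}
By Lemma~\ref{lemF}, $\Lambda=\ell/(Nw)$ has this property. We will improve it to $1/N$.

Fix $f$, and abbreviate $A=A_f$, $B=B_f$, $Q=Q_f$. Let $S\in\cS_k$ and $p=k+1$. Let $\mathbf u_k(S)$ be the pair of $k\times k$ corners of $\bar B(S)$ and $\bar Q(S)$. In matrix equations, $\bar B$ and $\bar Q$ stand for these corners. Define the $k\times k$ matrices
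\[
U_{lj}=\partial_{pl}\bar B_{pj},\qquad V_{ij}=\partial_{ip}\bar Q_{pj}.
\]

\begin{lemma}\label{lemsys}
On $\cS_k$ we have
\begin{align}
\bar B&=SU+\phi^{-2}e_1,\label{E1}\\
\phi\bar Q&=S^T\bar B+\phi U+e_2,\label{E2}\\
\bar Q&=\Delta\Gamma_{f'}I+S^TV+e_3,\label{E3}\\
\lambda\bar B&=\phi S\bar Q+V+e_4.\label{E4}
\end{align}
Each $e_\nu$ has the form $\mathcal K\mathbf u_{k+1}+\cO(\Lambda)$, with an operator $\mathcal K$ of size $\varrho$ that does not depend on $f$.
\end{lemma}

\begin{proof}
Let $i,j,l\le k$. In each sum over $n$ below, the expectations of the terms with $n>k$ are equal, by exchangeability of the rows or of the columns. They may therefore all be replaced by the term $n=p$, which involves only $\mathbf u_{k+1}$.

\emph{Rotation of two rows.} For orthogonal $O$ we have $B(OZ)=OB(Z)$. Differentiating a rotation of the rows $i$ and $p$ gives
\[
B_{ij}=\sum_{n\le N}(Z_{in}\partial_{pn}-Z_{pn}\partial_{in})B_{pj}.
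\]
Apply Lemma~\ref{lemIBP}. The terms $s\,\partial_{in}\partial_{pn}\bar B_{pj}$ cancel, and the row $p$ of $S$ is zero. Hence
\[
\bar B_{ij}=(SU)_{ij}+\sum_{n\le N}(\cR_{in}\partial_{pn}-\cR_{pn}\partial_{in})\bar B_{pj}+\cO(Ns^2).
\]
Since $N\varrho/M=\phi^{-2}\varrho$ and $Ns^2=\phi^{-2}/N$, this is \eqref{E1}.

\emph{The identity $Z^TB=HA$.} By \eqref{loc} and \eqref{Lam}, $\overline{(HA)}_{lj}=\phi\bar Q_{lj}+\cO(\Lambda)$. By Lemma~\ref{lemIBP},
\[
\overline{(Z^TB)}_{lj}=(S^T\bar B)_{lj}+s\sum_{n\le M}\partial_{nl}\bar B_{nj}+\sum_{n\le M}\cR_{nl}\bar B_{nj}+\cO(Ms^2).
\]
The second term on the right is $\phi U_{lj}+\cO(s)$, and $Ms^2=1/N$. This is \eqref{E2}.

\emph{Rotation of two columns.} We have $Q(ZO)=O^TQ(Z)O$. Differentiating a rotation of the columns $l$ and $p$ gives
\[
Q_{lj}-\delta_{lj}Q_{pp}=\sum_{n\le M}(Z_{nl}\partial_{np}-Z_{np}\partial_{nl})Q_{pj}.
\]
As in the first case,
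\[
\bar Q_{lj}=\delta_{lj}\bar Q_{pp}+(S^TV)_{lj}+\sum_{n\le M}(\cR_{nl}\partial_{np}-\cR_{np}\partial_{nl})\bar Q_{pj}+\cO(1/N).
\]
By exchangeability, $\bar Q_{pp}=N^{-1}\overline{\Tr Q}+\cO(1/N)$, and the same holds for $Q_{\tilde f}$. Take the trace in \eqref{loc} and multiply by $s=1/(\phi N)$. With \eqref{dil} and \eqref{Lam} this gives $\bar Q_{pp}=\Delta\Gamma_{f'}+\cO(\Lambda)$. This is \eqref{E3}.

\emph{The identity $\lambda B=\phi ZQ$.} Lemma~\ref{lemIBP} and $\phi s=1/N$ give
\[
\lambda\bar B_{ij}=\phi(S\bar Q)_{ij}+\frac1N\sum_{n\le N}\partial_{in}\bar Q_{nj}+\phi\sum_{n\le N}\cR_{in}\bar Q_{nj}+\cO(s).
\]
The second term on the right is $V_{ij}+\cO(1/N)$, and $\phi N\varrho/M\le\varrho$. This is \eqref{E4}.
\end{proof}

\subsection{Solving the system}

Put $T=S^TS$ and
\begin{gather*}
P=(\phi+T)(\phi^{-1}+T)-\lambda T=1-xT+T^2,\\
g_1=\Delta\Gamma_{f'}I+e_3+S^T(\lambda\phi^{-2}e_1-e_4),\qquad g_2=e_2+\phi^{-2}S^Te_1 .
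\end{gather*}
Equations \eqref{E1} and \eqref{E2} give $\phi\bar Q=(\phi+T)U+g_2$. Equations \eqref{E1}, \eqref{E3} and \eqref{E4} give $(1+\phi T)\bar Q=\lambda TU+g_1$. Eliminating $\bar Q$, we get $PU=g_1-(\phi^{-1}+T)g_2$. Therefore
\begin{equation}\label{sol}
\begin{aligned}
\bar B&=SP^{-1}g_1-S(\phi^{-1}+T)P^{-1}g_2+\phi^{-2}e_1,\\
\bar Q&=(1+T/\phi)P^{-1}g_1-(\lambda/\phi)TP^{-1}g_2,\\
S^T\bar B&=TP^{-1}g_1-T(\phi^{-1}+T)P^{-1}e_2+\phi^{-2}\bigl(1-(x+\phi^{-1})T\bigr)P^{-1}S^Te_1 .
\end{aligned}
\end{equation}

We claim that $P$ is invertible, and that the coefficients of $\Delta\Gamma_{f'},e_1,\dots,e_4$ in \eqref{sol} are bounded in every $C^n(\cS_k)$, uniformly in $N$. Let $\hat S=\bigl(\begin{smallmatrix}0&S\\S^T&0\end{smallmatrix}\bigr)$. Each coefficient is a linear combination, with bounded scalars, of blocks of the matrices
\[
\hat S^n(1-x\hat S^2+\hat S^4)^{-1},\qquad0\le n\le4 .
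\]
Such a matrix is a product of four factors of the form $(\hat S-z)^{-1}$ or $1+z(\hat S-z)^{-1}$, where $z$ runs over the roots of $1-xz^2+z^4$. At the lower edge these roots tend to $\pm i$, and $\hat S$ is real symmetric. At the upper edge they tend to $\pm1$, and $\|\hat S\|\le k^2R\to0$. In both cases the factors and their derivatives are bounded. This proves the claim.

Put $\mathfrak h_k(S)=\Tr S^T\bar B$. By \eqref{sol} and Lemma~\ref{lemsys},
\[
\mathbf u_k=\Delta\,\mathbf a_k\Gamma_{f'}+\mathcal K_k\mathbf u_{k+1}+\cO(\Lambda),\qquad
\mathfrak h_k=\Delta\Tr(TP^{-1})\Gamma_{f'}+\mathcal K'_k\mathbf u_{k+1}+\cO(\Lambda).
\]
Here $\mathbf a_k=\cO(1)$, the operators $\mathcal K_k,\mathcal K_k'$ have size $\varrho$, and none of them depends on $f$. Fix $m$ with $\varrho^m\le1/N$, and substitute the first relation $m$ times. The remaining term is $\cO(1/N)$, because $\mathbf u_{k+m+1}=\cO(1)$ by Lemma~\ref{lemF}. We obtain
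\begin{equation}\label{iter}
\mathbf u_k=\cO(\Delta+\Lambda),\qquad
\mathfrak h_k=\Delta\bigl(\Tr(TP^{-1})+\mathcal L_k\bigr)\Gamma_{f'}+\cO(\Lambda),
\end{equation}
where $\mathcal L_k$ has size $\varrho$ from $\cS_{k+m}$ to $\cS_k$.

The first bound, with $\Lambda=\ell/(Nw)$, holds for every test function and every $k$. By \eqref{scales2},
\[
\phi\ell\Bigl(\Delta+\frac\ell{Nw}\Bigr)=\frac1N+\frac{\phi\ell^2}{Nw}\le\frac CN .
\]
So \eqref{Lam} holds with $\Lambda=1/N$, and hence so does \eqref{iter}.

\begin{proof}[Proof of Theorem \ref{thmR}]
Define
\[
(\mathcal Ig)(S)=2\int_0^1\bigl(g(tS)-g(0)\bigr)\frac{\mathrm dt}t .
\]
Since $R\le N$, we have $\|\mathcal Ig\|_{C^n(\cS_k)}\le C\log N\,\|g\|_{C^{n+1}(\cS_k)}$. Thus $\mathcal I$ has size $1$. As $\nabla\Gamma_f=2\bar B$, we have $\Gamma_f=\Gamma_f(0)+\mathcal I\mathfrak h_k$ on $\cS_k$. By \eqref{iter},
\[
\Gamma_f=\Gamma_f(0)+\Delta\,\mathcal J_k\Gamma_{f'}+\cO(1/N),\qquad\mathcal J_k=\mathcal I\circ\bigl(\Tr(TP^{-1})+\mathcal L_k\bigr).
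\]
Apply this to $f$ with $k=1$, to $f'$ with $k=1+m$, and to $f''$ with $k=1+2m$. Since $\Gamma_{f'''}=\cO(1)$ and $\Delta^3\le C/N$, we get the stated expansion with
\[
\gamma_1=\mathcal J_11,\qquad\gamma_2=\mathcal J_1\mathcal J_{1+m}1 .
\]
Dropping the operators $\mathcal L_k$ changes these functions by $\cO(\varrho)$. On $\cS_1=[-R,R]$, what remains of $\mathcal J_k$ is the map $g\mapsto\int_0^u\gamma'(u')g(u')\dd u'$. It sends $1$ to $\gamma$, and $\gamma$ to $\gamma^2/2$. Finally, $\gamma_1$ is built from finitely many derivatives and integrals of functions that are smooth in $(S,c)$, and $\mu$ enters only through the operators $\cR_{ij}$. This gives the asserted continuity.
\end{proof}

\end{document}
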